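# Optimal decompositions of polynomial arrangements over the reals and other local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the arrangement of $n$ real algebraic hypersurfaces of bounded degree in $\mathbb R^d$ can be decomposed into $O(n^d)$ cells of constant description complexity. This settles the decomposition problem for arrangements. The previous bound was $O(n^{2d-4+\varepsilon})$ for $d\ge4$. We also obtain cuttings of optimal size. The proof works over every local field. Over $\mathbb Q_p$ it gives the optimal bound on VC density, answering a question of Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko.

## 1. Introduction

### 1.1 The problem and previous results

Take $n$ polynomials of bounded degree on $\mathbb R^d$. Their arrangement has $O(n^d)$ cells, but a single cell may need many polynomials to describe it. The *decomposition problem* asks how many pieces are needed if each piece must be described by a bounded number of polynomials of bounded degree. See [AM] and [AMS, §1] for the problem and its role in computational geometry.

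The answer is at least of order $n^d$. This order was known to suffice for hyperplanes and for $d\le2$. In general the best bounds came from vertical decomposition:

- Chazelle, Edelsbrunner, Guibas and Sharir [CEGS] proved $O(n^{2d-3}\beta(n))$ for $d\geq3$, where $\beta$ is unbounded but grows very slowly.
- Koltun [Ko] improved this to $O(n^{2d-4+\varepsilon})$ for $d\ge4$.

Recent work [AES] treats substructures of arrangements in dimensions three and four. Polynomial partitioning [GK] bypasses the problem in several applications [AMS], but the complexity of its cells grows with the size of the partition.

Less was known over $\mathbb Q_p$. The best exponent for decompositions and cuttings was $3d-2$, due to Anderson [An] together with the cutting lemma of [CGS]. Even for the number of truth patterns of $n$ sets from a definable family, the best exponent was $2d-1$ [ADHMS, Theorem 1.2]. Those authors left open whether it is optimal. Basu and Patel [BP] obtained the exponent $d$ for patterns over algebraically closed valued fields.

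### 1.2 Results

Let $K$ be a local field, that is, $\mathbb R$, $\mathbb C$, or a finite extension of $\mathbb Q_p$ or $\mathbb F_p((t))$. We use the usual absolute value. In the non-archimedean case a uniformizer has absolute value $1/q$, where $q$ is the size of the residue field.

Fix a homomorphism $\chi$ with open kernel from $K^\times$ to a finite group, and let $\chi(0)$ be a new symbol $0$. The main example is $K=\mathbb R$ with $\chi=\operatorname{sign}$. A polynomial $f$ **crosses** a set if $\chi\circ f$ is not constant on it.

Fix $d,D\ge1$. A **cell of complexity at most $C$** is a Boolean combination of at most $C$ subsets of $K^d$ of the forms
$$\{x:\chi(g(x))=a\},\qquad \{x:|g(x)|<|g'(x)|\},$$
where $g,g'$ are polynomials of degree at most $D$. Over $\mathbb R$ such a set is defined by sign conditions on at most $2C$ polynomials of degree at most $D$.

For $X\subseteq K^d$, let $H_X(E)$ be the dimension of the space of functions $X\to K$ given by polynomials of degree at most $E$. Thus $H_X(E)\le\binom{E+d}{d}$.

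**Theorem 1 (decomposition).** There is a constant $C=C(K,\chi,d,D)$ with the following property. Let $f_1,\dots,f_n\in K[x_1,\dots,x_d]$ have degree at most $D$, with $n\ge1$. Then $K^d$ can be partitioned into at most $Cn^d$ cells of complexity at most $C$, none of which is crossed by any $f_i$.

More generally, every $X\subseteq K^d$ is covered by at most $C\,H_X(Cn)$ pairwise disjoint cells with these properties.

No general position is assumed. If $X$ lies in a fixed variety of dimension $e$, the second bound is $O(n^e)$.

**Theorem 2 (cuttings).** The constant can be chosen so that, for every $\rho\ge1$, the space $K^d$ can be partitioned into at most $C\rho^d$ cells of complexity at most $C$, each crossed by at most $n/\rho$ of the $f_i$.

**Corollary 3 (the decomposition problem).** For any $n$ real polynomials of degree at most $D$, the space $\mathbb R^d$ can be partitioned into $O_{d,D}(n^d)$ semialgebraic sets on which all the polynomials have constant sign. Each set has description complexity $O_{d,D}(1)$ and is homeomorphic to $(0,1)^k$ for some $k\geq 0$. The order $n^d$ is optimal.

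**Corollary 4 ($p$-adic VC density).** Let $K$ be a finite extension of $\mathbb Q_p$, and let $\varphi(x;y)$ be a formula in the language of valued fields. Any $n$ instances $\varphi(x;b_1),\dots,\varphi(x;b_n)$ have $O(n^{|x|})$ truth patterns. Dually, in the notation of [ADHMS], $\varphi$ has VC density at most $|y|$. This bound is optimal.

Section 6 also derives incidence bounds, including the Szemerédi–Trotter bound over $\mathbb F_q((t))$.

Our decomposition is a new construction. We prove no bound on the vertical decomposition itself, and we do not claim that our cells form a cell complex.

### 1.3 The idea and its sources

The proof has a parallel in an idea of Onshuus and Vicaría [OV]. To control measures on a valued field, they surround each type by a "stable–value group neighborhood". This decides a given formula through finitely many conditions on valuations and finitely many on residues. Distality of the value group handles the conditions on valuations, and compactness gives a finite cover. They then identify generically stable measures with Radon measures on the Berkovich space. The basic examples are Chambert-Loir's measures [CL], whose total mass is an intersection number.

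The regions of Section 2 resemble such neighborhoods, for $n$ polynomials at once. All the conditions on orders of magnitude follow from boundedly many extremal ones, which parallels the distality step. The residue data become a point in a compact box of bounded dimension. In this form the construction also makes sense over $\mathbb R$.

To count the regions, we attach to the arrangement a metric $\max_I|\Omega_I|$, where the $\Omega_I$ are polynomials of degree $O(n)$. Its Chambert-Loir measure has mass $O(n^d)$, which suggests the answer. The proof uses only the elementary counterpart of that mass, the dimension of a space of polynomials. No theorem of [OV] or [CL] is needed.

Several other ingredients have precedents:

- Linearization is used in [AM], and bases of maximal volume go back to Auerbach.
- The map $\Omega$ is the logarithmic Gauss map of a hyperplane arrangement, as in [Ka].
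- Our regions behave like Macbeath regions in convex geometry.
- Bounding rank through entrywise powers is familiar from [Al].
- We combine different zero patterns as in [RBG].
- The two-level sampling in Section 5 follows [CF].

**Conventions.** The letter $C$ denotes constants that depend only on $K,\chi,d,D$ and may change from line to line. Constants $C_\delta$ may also depend on $\delta$. Every norm $\|\cdot\|$ is a maximum norm. Fix $\epsilon\in(0,1]$ such that $\chi(1+t)=1$ whenever $|t|<\epsilon$, and put
$$r_0=\binom{D+d}{d},\qquad \delta_0=\frac{\epsilon}{2r_0}.$$
We use the elementary fact that, for $0<\eta\le T$, a ball of radius $T$ in $K$ is a union of at most $(CT/\eta)^2$ sets of diameter less than $\eta$.

## 2. Charts and regions

Add $f_0=1$ to the family, and allow $n=0$. Write $x\sim x'$ if $\chi(f_i(x))=\chi(f_i(x'))$ for all $i$.

### 2.1 Strata and the polynomials $\Omega_I$

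A **stratum** is a nonempty set of the form
$$S=\{x\in K^d: f_i(x)=0\iff i\in Z\}.$$
The strata partition $K^d$, and $\sim$-equivalent points lie in the same stratum. Fix a stratum $S$ and introduce the following notation:

- $N=\{0,\dots,n\}\setminus Z$.
- $U$ is the linear span of the $f_i$ with $i\in Z$.
- $V\supseteq S$ is the common zero set of $U$.
- $W$ is the span of the images of the $f_i$, $i\in N$, in the vector space $K[x]/U$.
- $r=\dim W$.

Since $1\notin U$, we have $1\le r\le r_0$. Call $I\subseteq N$ a **basis** if the images of the $f_k$, $k\in I$, form a basis of $W$.

Fix a nonzero alternating $r$-linear form $\det$ on $W$. For each $r$-element set $I\subseteq N$, listed in increasing order, put
$$\Omega_I=\det(f_k:k\in I)\prod_{i\in N\setminus I}f_i .$$
This is a polynomial of degree at most $nD$. It is zero if $I$ is not a basis, and it has no zero on $S$ if $I$ is a basis. Let $\Omega(x)$ be the vector $(\Omega_I(x))_I$.

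Given a basis $I$, write $f_i\equiv\sum_{k\in I}a_{ik}f_k \pmod U$ for $i\in N$. On $S$ define
$$m_{ik}=a_{ik}f_k/f_i .$$
By multilinearity of $\det$, the following identities hold on $S$:
$$\sum_{k\in I}m_{ik}=1,\qquad \frac{\Omega_J}{\Omega_I}=\det(m_{ik})_{i\in J,\,k\in I}. \tag{1}$$
If $a_{ik}\ne0$, then $I[k\to i]:=(I\setminus\{k\})\cup\{i\}$ is a basis, and
$$m_{ik}=\pm\,\Omega_{I[k\to i]}/\Omega_I . \tag{2}$$

### 2.2 The chart at a point

Let $z\in S$. Make the following three choices. Break ties by taking the first candidate, using the lexicographic order for sets.

**(a)** Choose a basis $I$ maximizing $|\Omega_I(z)|$. Equivalently, $I$ maximizes
$$|\det(f_k:k\in I)|\Big/\prod_{k\in I}|f_k(z)|.$$

**(b)** For each $i\in N$, let $j(i)$ be the index $k\in I$ maximizing $|a_{ik}f_k(z)|$. Then $a_{i,j(i)}\ne0$. Also $j(k)=k$ for $k\in I$, so $j:N\to I$ is surjective.

**(c)** For $l,k\in I$, let $e(l,k)$ be the index $i\in j^{-1}(l)$ maximizing $|a_{ik}/a_{il}|$. For this $i$, put
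$$c_{lk}=a_{ik}/a_{il},\qquad B_{lk}=I[l\to i].$$

The **chart at $z$** is the tuple $y=(y_{lk})_{l,k\in I}$ of $r^2$ rational functions
$$y_{lk}=c_{lk}\,f_k/f_l .$$

Let $i\in N$ and $l=j(i)$. By (c), we can write $a_{ik}/a_{il}=b_{ik}c_{lk}$ with $|b_{ik}|\le1$, taking $b_{ik}=0$ if $c_{lk}=0$. Put
$$u_i=\sum_{k\in I}b_{ik}\,y_{lk}.$$
At every point of $V$ where no $f_k$ with $k\in I$ vanishes, we have
$$f_i=a_{il}\,f_l\,u_i . \tag{3}$$
On $S$ it follows that
$$m_{ik}=b_{ik}y_{lk}/u_i,\qquad m_{il}=1/u_i . \tag{4}$$

With $e=e(l,k)$ we have $y_{lk}=m_{ek}/m_{el}$. So by (2), either $y_{lk}$ is identically zero, or
$$y_{lk}=\pm\,\Omega_{I[k\to e]}/\Omega_{B_{lk}}\quad\text{on }S. \tag{5}$$

At the point $z$ itself, (a) and (2) give $|m_{ik}(z)|\le1$. By (b) and (1), $|m_{i,j(i)}(z)|$ is the largest of the numbers $|m_{ik}(z)|$, and it is at least $1/r$. Therefore
$$\|y(z)\|\le1,\qquad |u_i(z)|\ge1,\qquad |\Omega_{B_{lk}}(z)|\ge\|\Omega(z)\|/r . \tag{6}$$

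### 2.3 Regions

For $0<\delta\le\delta_0$, use the chart at $z$ to define the **region**
$$\Delta(z,\delta)=\bigl\{x\in V:\ \chi(f_k(x))=\chi(f_k(z))\text{ for all }k\in I,\ \ \|y(x)-y(z)\|<\delta\bigr\}.$$
It contains $z$ and increases with $\delta$.

Every region is a cell of complexity at most $C$. Indeed, $V$ is defined by at most $r_0$ equations, and the last condition consists of the $r^2$ inequalities
$$|c_{lk}f_k(x)-y_{lk}(z)f_l(x)|<|\tau f_l(x)|,$$
where $\tau\in K$ has the least absolute value that is at least $\delta$.

## 3. Comparing regions

Different regions use different charts. We compare them through a distance that does not depend on a chart.

For vectors $\xi,\xi'$, let $\xi\wedge\xi'$ have coordinates $\xi_I\xi'_J-\xi_J\xi'_I$. For $x,x'$ in the same stratum, put
$$\operatorname{dist}(x,x')=\frac{\|\Omega(x)\wedge\Omega(x')\|}{\|\Omega(x)\|\,\|\Omega(x')\|}.$$
This is symmetric and is unchanged when either vector is rescaled. It satisfies
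$$\operatorname{dist}(x,x'')\le2\operatorname{dist}(x,x')+\operatorname{dist}(x',x''). \tag{7}$$
To see this, rescale the three vectors to $\xi,\xi',\xi''$ of norm $1$, with $\xi'_J=1$ for some $J$. Then $\|\xi-\xi_J\xi'\|\le\|\xi\wedge\xi'\|$, and (7) follows from
$$\xi\wedge\xi''=(\xi-\xi_J\xi')\wedge\xi''+\xi_J\,\xi'\wedge\xi''.$$

Let $0<\theta\le1$, and use the chart at $z\in S$. Call $x\in V$ **$\theta$-regular for $z$** if no $f_k$ with $k\in I$ vanishes at $x$, and
$$\|y(x)\|\le1/\theta,\qquad |u_i(x)|\ge\theta\quad\text{for all }i\in N.$$
By (3), such a point lies in $S$.

**Lemma 5.** Let $x,x'$ be $\theta$-regular for $z$, and put $\eta=\|y(x)-y(x')\|$.

1. We have $\operatorname{dist}(x,x')\le C\theta^{-2r-1}\eta$.
2. If $\eta<\epsilon\theta/r$ and $\chi(f_k(x))=\chi(f_k(x'))$ for all $k\in I$, then $x\sim x'$.

*Proof.* Since $|b_{ik}|\le1$, we have $|u_i(x)-u_i(x')|\le r\eta$. Under the hypotheses of part 2, this gives $|u_i(x')/u_i(x)-1|<\epsilon$. Part 2 now follows from (3).

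By (4), we have $|m_{ik}|\le\theta^{-2}$ at both points, and
$$|m_{ik}(x)-m_{ik}(x')|\le\theta^{-1}\eta+r\theta^{-3}\eta\le(r+1)\theta^{-3}\eta .$$
Put $\xi=\Omega(x)/\Omega_I(x)$ and $\xi'=\Omega(x')/\Omega_I(x')$. By (1), their coordinates are $r\times r$ determinants in the $m_{ik}$. Hence
$$\|\xi-\xi'\|\le r!\,r\,\theta^{-2(r-1)}(r+1)\theta^{-3}\eta .$$
Finally, $\|\xi\wedge\xi'\|=\|\xi\wedge(\xi'-\xi)\|\le2\|\xi\|\,\|\xi'-\xi\|$, and $\|\xi'\|\ge1$. This proves part 1. ∎

**Lemma 6.** Let $0<\delta\le\delta_0$. Every point of $\Delta(z,\delta)$ is $\frac12$-regular for $z$. Moreover, for a constant $A_0=A_0(d,D)\ge1$,
$$\{x\sim z:\operatorname{dist}(z,x)<\delta/A_0\}\ \subseteq\ \Delta(z,\delta)\ \subseteq\ \{x\sim z:\operatorname{dist}(z,x)\le A_0\delta\}.$$
In particular, no $f_i$ crosses a region.

*Proof.* Let $x\in\Delta(z,\delta)$. By (6), we have $\|y(x)\|\le2$ and $|u_i(x)|\ge1-r\delta\ge\frac12$. So $x$ and $z$ are both $\frac12$-regular for $z$. Since $\|y(x)-y(z)\|<\delta\le\epsilon/(2r)$, Lemma 5 gives the second inclusion.

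For the first inclusion, take $A_0\ge2r_0^2$. Suppose that $x\sim z$ and $t:=\operatorname{dist}(z,x)<\delta/A_0$. Then $t\le1/(2r)$. Rescale $\Omega(z),\Omega(x)$ to vectors $\xi,\xi'$ of norm $1$, and choose $J$ with $|\xi'_J|=1$. For $B=B_{lk}$, (6) gives $|\xi_B|\ge1/r$, so
$$|\xi'_B|\ge|\xi_J\xi'_B|\ge|\xi_B\xi'_J|-t\ge\frac1{2r}.$$
By (5),
$$|y_{lk}(x)-y_{lk}(z)|\le\frac{t}{|\xi_B|\,|\xi'_B|}\le2r^2t<\delta .$$
Thus $x\in\Delta(z,\delta)$. ∎

Put $A=6A_0^2$.

**Lemma 7.** If $A\delta\le\delta_0$ and $\Delta(z,\delta)$ meets $\Delta(z',\delta)$, then $\Delta(z',\delta)\subseteq\Delta(z,A\delta)$.

*Proof.* Let $w$ lie in both regions, and let $x\in\Delta(z',\delta)$. Then $z\sim w\sim z'\sim x$. By (7) and Lemma 6,
$$\operatorname{dist}(z,x)\le2\operatorname{dist}(z,w)+2\operatorname{dist}(w,z')+\operatorname{dist}(z',x)\le5A_0\delta<A\delta/A_0 .$$
Now apply the first inclusion of Lemma 6. ∎

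## 4. Counting regions

A **$\delta$-packing** is a set $P\subseteq K^d$ whose regions $\Delta(x,\delta)$, $x\in P$, are pairwise disjoint. We first prove a local bound that does not depend on $n$. Put $a=4r_0^2(r_0+1)$.

**Lemma 8.** For every $z$ and every $0<\theta\le1$, a $\delta$-packing contains at most $C_\delta\theta^{-a}$ points that are $\theta$-regular for $z$.

*Proof.* Use the chart at $z$. Put $\eta=c\,\theta^{2r+1}$, where $c\in(0,1]$ is small enough in terms of $\delta$ and the fixed data. Partition the box $\{\|y\|\le1/\theta\}\subseteq K^{r^2}$ into at most
$$\bigl(C/(\theta\eta)\bigr)^{2r^2}\le C_\delta\theta^{-a}$$
sets of diameter less than $\eta$.

Classify the $\theta$-regular points $x$ by the set containing $y(x)$ and by the values $\chi(f_k(x))$, $k\in I$. There are at most $C_\delta\theta^{-a}$ classes. If $x,x'$ lie in the same class, Lemma 5 and the choice of $c$ give $x\sim x'$ and $\operatorname{dist}(x,x')<\delta/A_0$. By Lemma 6, applied with centre $x$, we get $x'\in\Delta(x,\delta)$. So each class contains at most one point of the packing. ∎

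Next we attach to each $z\in S$ a polynomial that is large at $z$, and is large only at points regular for $z$. Using the chart at $z$, define
$$g_z=\Omega_I\prod_{l,k\in I}\Omega_{B_{lk}},\qquad h_z(x)=\frac{|g_z(x)|}{\|\Omega(x)\|^{r^2+1}}\quad(x\in S).$$
Then $\deg g_z\le(r_0^2+1)nD$ and $0\le h_z\le1$.

**Lemma 9.** We have $h_z(z)\ge r^{-r^2}$. If $x\in S$ and $h_z(x)\ge\theta$, then $x$ is $\theta$-regular for $z$.

*Proof.* The first claim follows from choice (a) and (6).

For the second, $h_z(x)$ is a product of factors that are at most $1$, so each factor is at least $\theta$. Thus $|\Omega_I(x)|$ and all the $|\Omega_{B_{lk}}(x)|$ are at least $\theta\|\Omega(x)\|$. By (5), $\|y(x)\|\le1/\theta$. By (4) and (2),
$$1/|u_i(x)|=|m_{i,j(i)}(x)|\le1/\theta$$
for every $i\in N$. ∎

**Lemma 10.** Let $M$ be an $s\times s$ matrix over $K$. Suppose that $|M_{ii}|\ge\alpha>0$ and $\sum_j|M_{ij}|\le\beta$ for every $i$. Then $\operatorname{rank}M\ge\alpha s/(4\beta)$.

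*Proof.* Keep each index independently with probability $\alpha/(2\beta)$. Call $i$ *good* if it is kept and the sum of $|M_{ij}|$ over the kept indices $j\ne i$ is less than $\alpha$. By Markov's inequality, a kept index is good with probability at least $\frac12$. So some outcome has at least $\alpha s/(4\beta)$ good indices.

The principal submatrix on the good indices is strictly diagonally dominant. It is therefore invertible, as one sees by considering the largest coordinate of a vector in its kernel. ∎

**Proposition 11.** Every $\delta$-packing $P\subseteq X$ satisfies
$$|P|\le C_\delta\,H_X(Cn)\le C_\delta(n+1)^d .$$

*Proof.* It suffices to treat finite $P$. Put $\kappa=a+1$.

*One stratum.* Let $S$ be a stratum and put $P_S=P\cap S$. For $x\in P_S$, let $\lambda(x)$ be a coordinate of $\Omega(x)$ of largest absolute value. Define the matrix
$$M_{zx}=\left(\frac{g_z(x)}{\lambda(x)^{r^2+1}}\right)^{\kappa}\qquad(z,x\in P_S).$$
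Then $|M_{zx}|=h_z(x)^\kappa$. By Lemma 9, the diagonal entries have absolute value at least $r^{-\kappa r^2}$.

By Lemmas 8 and 9, for each integer $\nu\ge0$ at most $C_\delta2^{(\nu+1)a}$ points $x\in P_S$ satisfy $2^{-\nu-1}<h_z(x)\le2^{-\nu}$. Hence
$$\sum_{x\in P_S}|M_{zx}|\le C_\delta\sum_{\nu\ge0}2^{(\nu+1)a}\,2^{-\nu(a+1)}=2^{a+1}C_\delta .$$
Lemma 10 gives $\operatorname{rank}M\ge|P_S|/C_\delta$.

Rescaling the columns turns $M$ into the matrix $(g_z(x)^\kappa)$. So there is $Q_S\subseteq P_S$ with $|Q_S|\ge|P_S|/C_\delta$ such that the polynomials $g_z^\kappa$, $z\in Q_S$, are linearly independent as functions on $P_S$.

*All strata.* Write $Z(S)$ for the set of indices that vanish on $S$, and put $F_S=\prod_{i\notin Z(S)}f_i$. We claim that the polynomials
$$F_S\,g_z^\kappa\qquad(S\text{ a stratum},\ z\in Q_S)$$
are linearly independent as functions on $P$.

Suppose there is a nontrivial relation. Among the strata occurring in it with a nonzero coefficient, choose $S$ with $Z(S)$ maximal under inclusion. For any other stratum $S'$ that occurs, some index $i$ lies in $Z(S)\setminus Z(S')$. Then $f_i$ divides $F_{S'}$, so $F_{S'}$ vanishes on $S$. Restrict the relation to $P_S$ and divide by $F_S$, which has no zero there. This contradicts the choice of $Q_S$ and proves the claim.

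These polynomials have degree at most $(1+\kappa(r_0^2+1))nD\le Cn$. Therefore $\sum_S|Q_S|\le H_X(Cn)$, and the proposition follows. ∎

From now on fix $\delta=\delta_0/A^3$.

**Proof of Theorem 1.** By Proposition 11, there is an inclusion-maximal $\delta$-packing $P\subseteq X$, and $|P|\le C\,H_X(Cn)$.

For each $x\in X$, maximality implies that $\Delta(x,\delta)$ meets some $\Delta(z,\delta)$ with $z\in P$. By Lemma 7, the regions $\Delta(z,A\delta)$, $z\in P$, therefore cover $X$.

Each of these regions meets at most $C$ others. Indeed, if $\Delta(z',A\delta)$ meets $\Delta(z,A\delta)$, then $z'\in\Delta(z,A^2\delta)$ by Lemma 7. So $z'$ is $\frac12$-regular for $z$, and Lemma 8 bounds the number of such $z'\in P$.

Order $P$, and remove from each region the earlier regions that meet it. The resulting sets are pairwise disjoint and cover $X$. Each is a Boolean combination of boundedly many regions, so it has complexity at most $C$. Each lies in a region, so no $f_i$ crosses it. Taking $X=K^d$ gives the first assertion. ∎

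## 5. Cuttings

For $R\subseteq\{1,\dots,n\}$, apply Sections 2–4 to the family consisting of $f_0$ and the $f_i$, $i\in R$, in the inherited order. Denote its regions by $\Delta_R(z,\cdot)$. Put $b=r_0^2+r_0$.

**Lemma 12.** For all $R$ and $z$ there is $R(z)\subseteq R$ with $|R(z)|\le b$ such that
$$R(z)\subseteq R'\subseteq R\quad\Longrightarrow\quad\Delta_{R'}(z,\cdot)=\Delta_R(z,\cdot).$$

*Proof.* Let $R(z)$ consist of the indices of a basis of $U$, the elements of $I$, and the indices $e(l,k)$, omitting $0$. Since $\dim U+r\le r_0$, this set has at most $b$ elements.

Passing from $R$ to $R'$ leaves $U$, $V$ and $W$ unchanged. In choice (a), in its second form, the candidates for $R'$ are among those for $R$, have the same values, and include $I$. So $I$ is chosen again. The coefficients $a_{ik}$ and the indices $j(i)$ are then unchanged for the remaining $i$. In choice (c), the candidates again form a subset containing the previous winner. Thus the chart and the regions are unchanged. ∎

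For $\sigma\subseteq K^d$, let $w(\sigma)$ be the number of $i\in\{1,\dots,n\}$ such that $f_i$ crosses $\sigma$. This number is monotone in $\sigma$.

**Lemma 13.** For $0<\pi\le1$ there is a partition $\mathcal P$ of $K^d$ into cells of complexity at most $C$ such that
$$\sum_{\sigma\in\mathcal P}\exp\bigl(\pi w(\sigma)/2\bigr)\le C(1+\pi n)^d .$$

*Proof.* For every $R$, fix a maximal $\delta$-packing $P_R\subseteq K^d$ for the family $R$.

Choose $R$ at random by including each index independently with probability $\pi$. Choose $R'\subseteq R$ by keeping each element independently with probability $\frac12$. Say that $z\in P_R$ *survives* if $R(z)\subseteq R'$. Given $R$, this has probability at least $2^{-b}$.

For $z'\in P_{R'}$, put $\Gamma(z')=\Delta_{R'}(z',A^2\delta)$. These sets depend only on $R'$.

Assign to each survivor $z$ a point $z'\in P_{R'}$ such that $\Delta_{R'}(z',\delta)$ meets $\Delta_{R'}(z,\delta)$. This is possible by maximality. Lemma 12 and two applications of Lemma 7 to the family $R'$ give
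$$\Delta_R(z,A\delta)\ \subseteq\ \Gamma(z')\ \subseteq\ \Delta_R(z,A^3\delta).$$
The first inclusion gives $w(\Delta_R(z,A\delta))\le w(\Gamma(z'))$. The second shows that no $f_i$ with $i\in R$ crosses $\Gamma(z')$. Call a point $z'\in P_{R'}$ *clean* if it has this last property.

By Lemma 12, the survivors form a $\delta$-packing for $R'$. Those assigned to $z'$ lie in $\Gamma(z')$, so there are at most $C$ of them by Lemmas 6 and 8. Consequently,
$$2^{-b}\,\mathbb E\sum_{z\in P_R}e^{\pi w(\Delta_R(z,A\delta))/2}\ \le\ C\,\mathbb E\sum_{z'\in P_{R'}\text{ clean}}e^{\pi w(\Gamma(z'))/2}. \tag{8}$$

Now condition on $R'$. No index in $R'$ crosses $\Gamma(z')$. Each index outside $R'$ belongs to $R$ independently, with probability
$$\frac{\pi/2}{1-\pi/2}\ge\frac\pi2 .$$
So $z'$ is clean with conditional probability at most $e^{-\pi w(\Gamma(z'))/2}$. By Proposition 11 and the moments of the binomial distribution, the right side of (8) is at most
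$$C\,\mathbb E|P_{R'}|\le C\,\mathbb E(1+|R'|)^d\le C(1+\pi n)^d .$$

Fix an $R$ for which the sum on the left of (8) is at most its expectation. Make the regions $\Delta_R(z,A\delta)$, $z\in P_R$, disjoint as in the proof of Theorem 1. Since $w$ is monotone, the resulting partition has the required property. ∎

**Proof of Theorem 2.** We first prove a weaker statement:

> For any $m\geq1$ polynomials of degree at most $D$ and any $t\ge1$, there is a partition of $K^d$ into at most $Ct^{2d}$ cells of complexity at most $C$, each crossed by at most $m/t$ of the polynomials.

Let $L$ be a large constant. If $m\le Lt^2$, use Theorem 1. Otherwise use Lemma 13 with $\pi=Lt^2/m$. It gives at most $C(1+Lt^2)^d$ cells, and each of them satisfies
$$w(\sigma)\le\frac{2m}{Lt^2}\log\bigl(C(1+Lt^2)^d\bigr).$$
If $L$ is large enough, this is at most $m/t$ for every $t\ge1$. The weaker statement follows.

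Now let $\rho\ge1$. If $\rho\ge n$, use Theorem 1. Otherwise take the partition $\mathcal P$ of Lemma 13 with $\pi=\rho/n$, and put $t_\sigma=\max(1,\pi w(\sigma))$.

If $t_\sigma=1$, keep $\sigma$. If $t_\sigma>1$, apply the weaker statement with $t=t_\sigma$ to the $w(\sigma)$ polynomials crossing $\sigma$, and intersect the resulting cells with $\sigma$.

Every cell so obtained has bounded complexity and is crossed by at most $w(\sigma)/t_\sigma\le n/\rho$ polynomials. The number of cells is at most
$$C\sum_{\sigma\in\mathcal P}t_\sigma^{2d}\le C\sum_{\sigma\in\mathcal P}e^{\pi w(\sigma)/2}\le C\rho^d .\qquad∎$$

## 6. Consequences

**Proof of Corollary 3.** Apply Theorem 1 with $K=\mathbb R$ and $\chi=\operatorname{sign}$. Each cell is defined by boundedly many polynomials of degree at most $D$. Cylindrical algebraic decomposition [BPR, Chapters 5 and 11] partitions such a set into boundedly many semialgebraic sets of bounded description complexity, each homeomorphic to an open cube. Apply it to each cell separately.

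For optimality, note that $n$ hyperplanes in general position determine at least $\binom nd$ sign patterns. ∎

The pieces are connected and sign-invariant, so each lies in one cell of the arrangement. Arrangements of semialgebraic sets of bounded complexity are handled by taking their defining polynomials. The same refinement applies to the cuttings of Theorem 2.

**Proof of Corollary 4.** By quantifier elimination [Mac, PR], $\varphi(x;y)$ is equivalent to a Boolean combination of finitely many conditions $g(x,y)=0$ and $g(x,y)\in(K^\times)^k$, where the $g$ are polynomials over $K$.

Let $m$ be a common multiple of the exponents $k$. The subgroup $(K^\times)^m$ is open and has finite index, so we may take $\chi$ to be the quotient map $K^\times\to K^\times/(K^\times)^m$. Apply Theorem 1 to the $O(n)$ polynomials $g(x,b_i)$. Every $\varphi(x;b_i)$ has constant truth value on each of the $O(n^{|x|})$ cells.

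Exchanging $x$ and $y$ gives the statement about VC density. The formula $x=y_1\vee\dots\vee x=y_d$ has VC density $d$, so the bound is optimal. ∎

Optimal cuttings give incidence bounds by a standard argument.

**Corollary 14.** Let $K$ be a local field, let $d_1,d_2\ge2$, and let $E\subseteq K^{d_1}\times K^{d_2}$ be a Boolean combination of conditions $\chi(g(x,y))=a$. Let $P\subseteq K^{d_1}$ and $Q\subseteq K^{d_2}$ have sizes $m$ and $n$. If the bipartite graph $E\cap(P\times Q)$ contains no $K_{s,s}$, then its number of edges is
$$O_{K,E,s}\Bigl(m^{\frac{d_2(d_1-1)}{d_1d_2-1}}\,n^{\frac{d_1(d_2-1)}{d_1d_2-1}}+m+n\Bigr).$$
In particular, $m$ points and $n$ lines in $\mathbb F_q((t))^2$ have $O_q\bigl((mn)^{2/3}+m+n\bigr)$ incidences.

*Proof.* We use [FPSSZ, Theorem 2.1], which says the following. Suppose a $K_{s,s}$-free bipartite graph has parts $P',Q'$ of sizes $m',n'$, and the neighborhoods of the vertices of $Q'$ have at most $ck^{e}$ traces on every $k$-element subset of $P'$. Then the graph has $O_{c,e,s}(m'n'^{\,1-1/e}+n')$ edges.

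By Theorem 1, this applies to every induced subgraph of our graph with $e=d_2$, and also with $e=d_1$ after exchanging the two sides. We obtain the two bounds
$$O\bigl(m'n'^{\,1-1/d_2}+n'\bigr),\qquad O\bigl(n'm'^{\,1-1/d_1}+m'\bigr). \tag{9}$$

Put $\rho=(m^{d_2}/n)^{1/(d_1d_2-1)}$. If $\rho<1$, the first bound in (9) gives $O(n)$ edges. Otherwise apply Theorem 2 to the polynomials $g(x,v)$, $v\in Q$. This gives $O(\rho^{d_1})$ cells. For each cell, all but $O(n/\rho)$ of the fibres $E_v$ either contain it or miss it.

A cell with at least $s$ points of $P$ is contained in fewer than $s$ of the fibres. By the first bound in (9), these cells together contribute
$$O\bigl(m(n/\rho)^{1-1/d_2}+n\rho^{d_1-1}+m\bigr)$$
edges. The other cells contain $O(\rho^{d_1})$ points of $P$ in total. By the second bound in (9), they contribute $O(n\rho^{d_1-1}+m)$ edges.

For our choice of $\rho$, both $m(n/\rho)^{1-1/d_2}$ and $n\rho^{d_1-1}$ equal the main term in the statement. For points and non-vertical lines, take $d_1=d_2=s=2$. Vertical lines add at most $m$ incidences. ∎

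Over $\mathbb R$ this bound is known [FPSSZ, TY]. For $n$ points and $n$ lines over $\mathbb F_p(t)$, Bays and Martin [BM] obtained the exponent $\frac32-\frac1{16p+14}$ and noted the lower bound $\frac43$, which Corollary 14 matches. See Tartarotti [T] for more recent bounds in this setting, obtained through distality. Lewko [L] treats the complementary regime in which $m$ and $n$ are small compared with a power of the characteristic.
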